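\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,thm-restate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\RP}{\mbox{\sf RP}}
\newcommand{\NP}{\mbox{\sf NP}}
\newcommand{\poly}{\mbox{\sf poly}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Mah}{\operatorname{M}}

\title{Turnpike Reconstruction in Randomised Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the turnpike problem, also known as partial digest: given the multiset of pairwise distances between $n$ points on a line, recover the points. Previous algorithms take time exponential in $n$ or polynomial in the largest distance. We show that, for distances written in binary, all solutions can be listed in randomised polynomial time. Hence the problem is not {\NP}-hard unless $\RP=\NP$. The result is unconditional. Our algorithm carries the method of random Galois conjugates over from cyclotomic identity testing to the roots of a sparse polynomial of exponential degree, and combines it with lattice reduction. Finally, we obtain the same bound for real distances in a comparison model, and for recovering a point set in any dimension from its difference vectors.
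\end{abstract}

\section{Introduction}\label{sec:intro}

Recovering a set of points from its pairwise distances is a basic inverse problem. It arises in X-ray crystallography~\cite{patterson}, in restriction-site mapping of DNA, and in computational geometry~\cite{SSL}. Whether the one-dimensional case can be solved in polynomial time, or is {\NP}-hard, has been open since at least the late 1980s~\cite{LW,SSL}. In this paper we solve it in randomised polynomial time.

In the \emph{Turnpike} problem the input is a multiset $\Delta$ of $\binom n2$ non-negative integers, written in binary. A \emph{solution} is a multiset of integers $0=x_1\le\cdots\le x_n$ such that $\Delta$ is the multiset of differences $x_j-x_i$ with $i<j$. Our main result is the following.

\begin{restatable}{theorem}{theomain}\label{theo:main}
There is a randomised polynomial-time algorithm that, given an instance of Turnpike, outputs only solutions and, with probability at least $1/2$, outputs all of them. In particular, deciding whether a solution exists is in {\RP}.
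\end{restatable}

The problem has a well-known algebraic form~\cite{RS}. Let $D=\max\Delta$, which we assume positive, and put
\[
f(x):=x^D\Big(n+\sum_{e\in\Delta}(x^e+x^{-e})\Big).
\]
Then $x_1,\ldots,x_n$ is a solution if and only if $P(x)=\sum_i x^{x_i}$ satisfies
\begin{equation}\label{eq:turnpike}
P(x)\cdot x^DP(1/x)=f(x).
\end{equation}
We identify a solution with its polynomial $P$. All exponents of $P$ lie in the set $S$ consisting of $0$ and the elements of $\Delta$. Thus we seek a short vector in $\Z^S$, a lattice of dimension $m:=|S|\le n^2$. The difficulty is that $f$ has exponential degree, so we cannot afford to factor it.

Our starting point is the approach to cyclotomic identity testing of Balaji, Perifel, Shirmohammadi, and Worrell~\cite{BPSW}. Building on Chen and Kao~\cite{CK} and Bl\"omer~\cite{blomer}, they test an identity in a number field of exponential degree by evaluating it, to polynomial precision, at a random Galois conjugate. The same can be done at a random root $\alpha$ of $f$. By~\eqref{eq:turnpike}, $P$ vanishes at $\alpha$ or at $1/\alpha$, and each alternative is a linear constraint on $P$. Conjugate roots behave alike, and a theorem of Smyth shows that the alternative matters for only $O(\log n)$ conjugacy classes. It would therefore suffice to recognise when two sampled roots behave alike.

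Lattice reduction on an approximation of $\alpha$ is the obvious tool for this, but it may return relations that hold only approximately. The method of random conjugates does not exclude these. It controls one relation at a time, with inverse-polynomial error, whereas lattice reduction chooses among exponentially many relations after seeing $\alpha$. The main new step, in Section~\ref{sec:rational}, deals with this. We attach to $\alpha$ a vector that either is close to a rational point or yields a new linear constraint, and we learn the quadratic equations that this vector satisfies. If they have a non-zero tangent vector at the rational point then we again get a new constraint. If they do not, then the vector is exactly rational.

Two variants reduce to Theorem~\ref{theo:main}.

\begin{restatable}{theorem}{theoapp}\label{theo:app}
The guarantee of Theorem~\ref{theo:main} also holds for the following problems.
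\begin{enumerate}
\item Turnpike with real distances, accessed by comparing $e-e'$ with $e''$ for $e,e',e''\in S$. Here the running time is polynomial in $n$.
\item Recovering $n$ points of $\Z^k$, up to translation, from the multiset of their difference vectors, where $k$ is part of the input.
\end{enumerate}
\end{restatable}

We have not tried to optimise the exponent of the running time, and we do not obtain a deterministic algorithm.

\subsection{Related work}

Rosenblatt and Seymour~\cite{RS} described sets with the same distances in terms of factorisations of $f$. Lemke and Werman~\cite{LW} solved Turnpike in time polynomial in $n$ and $D$ by factoring $f$. Skiena, Smith, and Lemke~\cite{SSL} gave a backtracking algorithm that takes $O(2^nn\log n)$ operations, and Zhang~\cite{zhang} found instances on which it is exponential. As far as we are aware, no algorithm polynomial in $n$ and $\log D$ was known. The use of Smyth's theorem to bound the number of solutions is from~\cite{SSL}. Daki\'c~\cite{dakic} studied semidefinite relaxations, and Daurat, G\'erard, and Nivat~\cite{DGN} studied the version with difference vectors. Variants with erroneous distances are {\NP}-hard~\cite{CEP}.

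General algorithms for sparse polynomials do not apply here. Deciding whether two such polynomials have a common factor is {\NP}-hard~\cite{plaisted}, and finding sparse factors of high degree is listed as an open problem by Roche~\cite{roche}. The algorithms of Filaseta, Granville, and Schinzel~\cite{FGS} treat the number of terms as a constant.

We borrow several ideas from polynomial factorisation. Kannan, Lenstra, and Lov\'asz~\cite{KLL} find algebraic relations from numerical approximations, at a precision polynomial in the degree. Encoding a factor by its logarithmic derivative is central to the algorithms of Gao~\cite{gao} and of Belabas et al.~\cite{BHKS}; our indicator polynomials are a variant of this. Splitting a sparse identity at a large gap between exponents is familiar from Lenstra~\cite{lenstra}. Local Taylor approximation near the unit circle is used for root finding by Moroz~\cite{moroz}.

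\section{Preliminaries}\label{sec:pre}

Logarithms are to base $2$, and $s$ denotes the length of the input. We identify a polynomial with its vector of coefficients. For $\deg p\le e$ we write $p^{[e]}:=x^ep(1/x)$, and $p^*:=p^{[\deg p]}$. Let $\theta:=x\frac{d}{dx}$. For $\alpha\neq0$, the multiplicity $\ord_\alpha p$ is the least $j$ with $\theta^jp(\alpha)\ne0$. By a Vandermonde argument it is less than the number of terms of $p$.

The \emph{Mahler measure} of $p=c\prod_i(x-\alpha_i)$ is $\Mah(p):=|c|\prod_i\max(1,|\alpha_i|)$. It is multiplicative, and $1\le\Mah(p)\le\|p\|_1$ for non-zero $p\in\Z[x]$. A non-zero algebraic number is \emph{reciprocal} if it is conjugate to its inverse. An irreducible polynomial other than $x$ is reciprocal if its roots are. Smyth~\cite{smyth} proved that a non-reciprocal irreducible integer polynomial has measure greater than $1.324>2^{2/5}$. This gives:

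\begin{proposition}\label{prop:smyth}
If $p\in\Z[x]$ and $p(0)\ne0$, then $p$ has at most $\frac52\log\|p\|_1$ non-reciprocal irreducible factors, counted with multiplicity.
\end{proposition}

Next is the bound on small conjugates from~\cite{CK,blomer,BPSW}, stated for a polynomial that may be reducible.

\begin{proposition}\label{prop:conj}
Let $F,h\in\Z[x]$ be non-zero, with $\deg F=d$ and $\deg h\le2d$. At most $d(\log\|h\|_1+2\log\|F\|_1)/b$ distinct roots $\alpha$ of $F$ satisfy $0<|h(\alpha)|<2^{-b}$.
\end{proposition}
\begin{proof}
Let $k$ be the number of such roots. Let $G\in\Z[x]$ be the primitive square-free divisor of $F$ whose roots are the roots of $F$ at which $h$ does not vanish. The resultant of $G$ and $h$ is a non-zero integer. Since $|h(\alpha)|\le\|h\|_1\max(1,|\alpha|)^{\deg h}$, we get
\[
1\le|\mathrm{Res}(G,h)|\le2^{-bk}\,\|h\|_1^d\,\Mah(G)^{2d}\le 2^{-bk}\,\|h\|_1^d\,\|F\|_1^{2d}.\qedhere
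\]
\end{proof}

Our algorithm has one precision parameter $b=\poly(s)$, which is fixed last. A rational number, vector, or polynomial is \emph{short} if its bit-length is bounded by a polynomial in $s$ that does not depend on $b$. Polynomials are in sparse representation. By Cramer's rule, a short vector has short coordinates with respect to a short basis.

\begin{proposition}\label{prop:sieve}
Suppose we are given a subspace $U\subseteq\Q^k$, an integer $B\geq 1$, and the coefficients of a linear form $\ell:\C^k\to\C$ to within $2^{-2b-2}$. Put $B':=2^{k+1}k^2B$. In polynomial time we can compute a subspace $U'\subseteq U$ and a basis of $U'\cap\Z^k$ such that:
\begin{enumerate}
\item $U'$ contains every $v\in U\cap\Z^k$ with $\|v\|_2\le B$ and $\ell(v)=0$;
\item every basis vector $v$ satisfies $\|v\|_2\le B'$ and $|\ell(v)|\le2^{-2b}B'$.
\end{enumerate}
\end{proposition}
\begin{proof}
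Round $2^{2b}\ell$ to a form $\widetilde\ell$ with Gaussian integer coefficients, with error at most $1$ in each. Compute a basis of $U\cap\Z^k$~\cite{schrijver}, and embed this lattice by $v\mapsto(v,\mathrm{Re}\,\widetilde\ell(v),\mathrm{Im}\,\widetilde\ell(v))$. The LLL algorithm~\cite{LLL} gives a basis $v_1,v_2,\ldots$ of the image whose Gram--Schmidt vectors $\hat v_j$ satisfy $\|v_i\|_2\le2^{(j-1)/2}\|\hat v_j\|_2$ for $i\le j$. Let $j$ be the last index with $\|\hat v_j\|_2\le2kB$, or $0$ if there is none. Let $U'$ be spanned by the preimages of $v_1,\ldots,v_j$.

A vector as in Item~1 has an image of norm at most $2kB$, so its expansion involves no $v_i$ with $i>j$. For Item~2, note that $\|v_i\|_2\le2^kkB$ for $i\le j$, and that $2^{2b}|\ell(v)|\le|\widetilde\ell(v)|+\sqrt k\|v\|_2$.
\end{proof}

We call this operation \emph{sieving} $U$ by $\ell$. In every use, $B$ is a short a priori bound on the vectors that have to survive. The new basis is then short, however many sieves came before. Sieving by $\ell=0$ just produces such a basis. Moreover, for $b$ large enough:
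\begin{equation}\label{eq:drop}
\text{if $|\ell(v)|\ge2^{-b}$ for some short $v\in U\cap\Z^k$, then $U'\ne U$.}
\end{equation}
Otherwise $v$ would be a short combination of the new basis, and Item~2 would give $|\ell(v)|<2^{-b}$.

\section{Identity Testing at a Random Root}\label{sec:sample}

For a cyclotomic polynomial it is easy to write down a random root. In this section we provide a substitute for an arbitrary sparse polynomial.

Let $F\in\Z[x]$ have degree $d\ge1$, with $F(0)\ne0$. Let $L$ bound the number of terms of $F$, as well as $\log d$ and $\log\|F\|_1$. A \emph{sample} is either empty or a pair $(k,\widetilde u)\in\{0,\ldots,d-1\}\times\Q(i)$. Such a pair \emph{represents} a root $\alpha$ of $F$ if
\[
\alpha=e^{(2\pi ik+u)/d}\quad\text{for some $u$ with }|u-\widetilde u|\le2^{-3b}.
\]
A sample may represent several roots. What we deduce from it will hold for each of them.

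\begin{restatable}{proposition}{propsample}\label{prop:sample}
Let $0<\varepsilon<1$ and $R:=\lceil4L/\varepsilon\rceil+4$. In time $\poly(L,1/\varepsilon,b)$ we can draw a random sample, called an $\varepsilon$-sample, with the following properties. If it is non-empty then it represents a root and $|\widetilde u|\le R+1$. For every set $Y$ of roots of $F$, the probability that it represents an element of $Y$ is
\begin{enumerate}
\item at most $R|Y|/d$, and
\item at least $1/\poly(L,1/\varepsilon)$ if $|Y|\ge\varepsilon d$.
\end{enumerate}
The bound in Item~2 does not depend on $b$.
\end{restatable}

The idea is to choose a random disc of radius about $R/d$ centred on the unit circle, and to replace $F$ there by a Taylor polynomial. The proof is in Appendix~\ref{app:sample}.

From now on $L$ and $1/\varepsilon$ are polynomial in $s$. Let $h\in\Z[x]$ be short and of degree at most $2d$. Evaluating $h$ at $e^{(2\pi ik+\widetilde u)/d}$ by power series gives $h(\alpha)$ to within $\|h\|_12^{O(R)-3b}$, for every represented root $\alpha$. For large $b$ this is accurate enough for Proposition~\ref{prop:sieve}.

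Now let $\mathcal H$ be a polynomial-size set of such polynomials, \emph{fixed before the sample is drawn}. Call the sample \emph{clean} if, for every represented root $\alpha$ and every $h\in\mathcal H$, either $h(\alpha)=0$ or $|h(\alpha)|\ge2^{-b}$. By Propositions~\ref{prop:conj} and~\ref{prop:sample},
\begin{equation}\label{eq:clean}
\Pr(\text{the sample is not clean})\le\poly(s)/b.
\end{equation}
At a clean sample, numerical evaluation decides exactly which members of $\mathcal H$ vanish.

\section{Recognising Roots That Behave Alike}\label{sec:core}

The algorithm maintains a subspace $V\subseteq\Q^S$ of candidates, with a short integer basis. Throughout this section we fix a solution $P$, and assume that $P\in V$ and $\dim V\ge2$. Note that $\deg P=D$, $P(0)\neq0$, and $\|P\|_1=n$.

\subsection{Truncation}

Let $g$ be the greatest common divisor of the elements of $V$, and put $\delta:=D-\deg g\ge1$. Only the roots of $P/g$ give new constraints, and they may be exponentially rare among the roots of $f$. We first pass to a polynomial in which they are common. The polynomial $g$ appears only in the analysis.

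For $e\in S$ let $p_{\le e}$ be the sum of the terms of $p$ of degree at most $e$. Call $e$ a \emph{cut} if $p_{\le e}\,q=q_{\le e}\,p$ for all $p,q\in V$. This can be checked on a basis, and $D$ is always a cut. Let $E$ be the least cut. For $p\in V$ define
\[
p^+:=p_{\le E}\qquad\text{and}\qquad p^-:=(p^+)^{[E]}.
\]
Put $F:=P^+P^-$ and $d:=2E$.

\begin{proposition}\label{prop:trunc}
There is $g_1\in\Q[x]$ of degree $E-\delta$ such that $p^+=g_1\cdot(p/g)$ for all $p\in V$. Furthermore $\deg P^+=E\le m\delta$, and $F$ can be computed from $V$ and $f$ in polynomial time.
\end{proposition}
\begin{proof}
Since $E$ is a cut, $p^+=\rho p$ for all $p\in V$, where $\rho:=P^+/P\ne0$. As $g$ is a $\Q[x]$-linear combination of elements of $V$, the product $g_1:=\rho g$ is a polynomial. The map $p\mapsto p^+$ is injective, so $E>0$. By minimality of $E$, some $p^+$ has degree exactly $E$. The largest degree of $p/g$ is $\delta$, and it is attained by $P$. Hence $\deg g_1=E-\delta$ and $\deg P^+=E$.

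Suppose that $e<e'$ are consecutive elements of $S$ with $e'-e>\delta$. Keeping the terms of degree at most $e+\delta$ in $p\cdot(q/g)=q\cdot(p/g)$ gives $p_{\le e}\cdot(q/g)=q_{\le e}\cdot(p/g)$. So $e$ is a cut. All gaps in $S$ below $E$ are therefore at most $\delta$, and $E\le m\delta$.

Finally, $p^-=g_1^*\,(p/g)^{[\delta]}$ and $p^{[D]}=g^*\,(p/g)^{[\delta]}$. Together with~\eqref{eq:turnpike} this gives
\[
F\cdot p\cdot p^{[D]}=f\cdot p^+\cdot p^-\qquad(p\in V).
\]
The exponents of $F$ lie in $T:=\{e+E-e':e,e'\in S,\ e,e'\le E\}$. For any non-zero basis vector $p$, the identity above is a linear system of polynomial size whose unique solution in $\Q^T$ is $F$.
\end{proof}

We have $F^*=F$, $F(0)\ne0$, and $\|F\|_1\le n^2$, and every root of $F$ has multiplicity less than $2n$. For a root $\alpha$ of $F$ and $\sigma\in\{+,-\}$, let
\[
a^\sigma(\alpha):=\min_{p\in V}\ord_\alpha p^\sigma .
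\]
Then $a^+(\alpha)=\ord_\alpha g_1$ and $a^-(\alpha)=\ord_\alpha g_1^*$. Call $\alpha$ \emph{free} if $\ord_\alpha F>a^+(\alpha)+a^-(\alpha)$. The free roots are exactly the roots of $(P/g)(P/g)^*$. This polynomial has degree $2\delta\ge d/m$, so
\begin{equation}\label{eq:free}
\text{$F$ has at least $\varepsilon_1d$ distinct free roots, where $\varepsilon_1:=1/(2nm)$.}
\end{equation}

\subsection{Indicator polynomials}

For $1\le\mu\le2n$ and $0\le i\le\mu$, define
\[
F_\mu:=\theta^\mu F\qquad\text{and}\qquad I_{\mu,i}:=\binom\mu i\,\theta^iP^+\cdot\theta^{\mu-i}P^- .
\]
The polynomials $I_{\mu,i}$ are unknown, but they are short vectors in $\Z^T$.

\begin{proposition}\label{prop:ind}
If $\ord_\alpha F=\mu$, then $I_{\mu,i}(\alpha)/F_\mu(\alpha)$ is $1$ when $i=\ord_\alpha P^+$, and $0$ otherwise.
\end{proposition}
\begin{proof}
Let $i_0:=\ord_\alpha P^+$, so that $\ord_\alpha P^-=\mu-i_0$. If $i<i_0$ then $\theta^iP^+(\alpha)=0$. If $i>i_0$ then $\theta^{\mu-i}P^-(\alpha)=0$. By the Leibniz rule $\sum_iI_{\mu,i}=F_\mu$, and $F_\mu(\alpha)\ne0$.
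\end{proof}

\subsection{Certifying rationality}\label{sec:rational}

For each $\mu$ we maintain a subspace $W_\mu\subseteq\Q^T$, with a short basis $N_1,\ldots,N_r$ of $W_\mu\cap\Z^T$. The \emph{signature} of a root $\alpha$ of multiplicity $\mu$ is
\[
y(\alpha):=\big(N_1(\alpha),\ldots,N_r(\alpha)\big)\big/F_\mu(\alpha)\in\C^r.
\]
As long as $W_\mu$ contains all the $I_{\mu,i}$, the signature determines $\ord_\alpha P^+$ and $\ord_\alpha P^-$. Our aim is to shrink $W_\mu$ until we meet a free root whose signature is rational, and hence shared by all its conjugates.

We also maintain a space $K_\mu$ of rational polynomials of degree at most $2$ in $r$ variables, with a short integer basis. To \emph{reset} $K_\mu$ is to set it to the space of all such polynomials. For $q\in K_\mu$ let
\[
h_q:=F_\mu^2\cdot q(N_1/F_\mu,\ldots,N_r/F_\mu),
\]
a polynomial in $x$ of degree at most $2d$. The procedure is shown in Figure~\ref{fig:sig}.

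\begin{figure}[t]
\begin{center}
\begin{tabular}{rp{.88\textwidth}}
\hline
\multicolumn{2}{c}{\bf Finding a Rational Signature}\\
\hline
&{\bf Input:} The space $V$, the cut $E$, and the polynomial $F$.\\\hline
&{\bf Output:} A sample representing a free root $\alpha$, its multiplicity $\mu$, a basis of $W_\mu$, and $z\in\Q^r$ with $y(\alpha)=z$.\\\hline
1:&For all $\mu$, set $W_\mu:=\Q^T$ and reset $K_\mu$.\\
2:&Draw $\varepsilon_1$-samples until one represents a free root $\alpha$. Set $\mu:=\ord_\alpha F$.\\
3:&If $h_q(\alpha)\ne0$ for some basis vector $q$ of $K_\mu$, then sieve $K_\mu$ by $q\mapsto h_q(\alpha)$ and go to Line~2.\\
4:&Sieve $W_\mu\times\Q$ by $(N,e)\mapsto N(\alpha)-eF_\mu(\alpha)$. Let $W'$ be the projection of the result to $W_\mu$. If $W'\ne W_\mu$, go to Line~7.\\
5:&From the basis found in Line~4 choose $r$ vectors $(\sum_jA_{ij}N_j,\,e_i)$ with $A$ invertible. Set $z:=A^{-1}(e_1,\ldots,e_r)^{\top}$.\\
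6:&If there is a non-zero $\tau\in\Q^r$ with $\nabla q(z)\cdot\tau=0$ for all $q\in K_\mu$, set $W':=\{\sum_jw_jN_j:w\cdot\tau=0\}$. Otherwise stop and return.\\
7:&Replace $W_\mu$ by the result of sieving $W'$ by $0$. Reset $K_\mu$ and go to Line~2.\\
\hline
\end{tabular}
\caption{Procedure for finding a root with rational signature}\label{fig:sig}
\end{center}
\end{figure}

For each sample, the set $\mathcal H$ of Section~\ref{sec:sample} consists of:
\begin{itemize}
\item $\theta^jF$ and $\theta^jp^\pm$, for $0\le j\le2n$ and $p$ in the basis of $V$;
\item $h_q$, for every $\mu$ and every $q$ in the current basis of $K_\mu$;
\item $N_jF_\mu^{[d]}-N_j^{[d]}F_\mu$, for every $\mu$ and every $N_j$ in the current basis of $W_\mu$.
\end{itemize}
These are all fixed before the sample is drawn. The first kind determines $\mu$ and $a^\pm(\alpha)$. The last kind is used in Section~\ref{sec:alg} to decide whether $y(\alpha)=y(1/\alpha)$.

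\begin{proposition}\label{prop:sig}
Suppose that $b$ is large enough and that all samples are clean. Then the procedure returns after $\poly(s)$ executions of Line~2. At that point $z$ is short, $y(\alpha)=z$, and $W_\mu$ contains $I_{\mu,0},\ldots,I_{\mu,\mu}$.
\end{proposition}
\begin{proof}
We maintain the following invariant for all $\mu$ and $i$. First, $I_{\mu,i}=\sum_jw_jN_j$ for some $w\in\Z^r$, which is then short. Second, $K_\mu$ contains the short polynomial
\[
q_w(y):=(w\cdot y)^2-w\cdot y .
\]
The invariant holds after Line~1. By Proposition~\ref{prop:ind} we have $w\cdot y(\alpha)\in\{0,1\}$, and so $q_w(y(\alpha))=0$.

It follows that the sieve in Line~3 keeps $q_w$. By~\eqref{eq:drop} it lowers $\dim K_\mu$. The sieve in Line~4 keeps one of $(I_{\mu,i},0)$ and $(I_{\mu,i},1)$, so $I_{\mu,i}\in W'$.

Suppose that Line~5 is reached. The matrix $A$ and the numbers $e_i$ are short, and hence so is $z$. We have $|F_\mu(\alpha)|\ge2^{-b}$ because the sample is clean. Item~2 of Proposition~\ref{prop:sieve} now gives
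\begin{equation}\label{eq:close}
\|y(\alpha)-z\|_2\le C\,2^{-b}\qquad\text{for some short }C.
\end{equation}
We distinguish the two cases of Line~6.

Suppose first that $\tau$ exists. Since $q_w\in K_\mu$,
\[
0=\nabla q_w(z)\cdot\tau=(2\,w\cdot z-1)\,(w\cdot\tau).
\]
By~\eqref{eq:close}, $w\cdot z$ is close to $0$ or $1$, so the first factor is non-zero. Hence $w\cdot\tau=0$, that is, $I_{\mu,i}\in W'$. Also $W'\ne W_\mu$. Thus, however it is reached, Line~7 lowers $\dim W_\mu$ and preserves the invariant.

Suppose now that there is no such $\tau$. Then the basis of $K_\mu$ contains $q_1,\ldots,q_r$ whose Jacobian matrix $J$ at $z$ is invertible. The matrix $J^{-1}$ is short. Since Line~3 was passed, $q_i(y(\alpha))=0$ exactly. By~\eqref{eq:close}, the short rational $q_i(z)$ has absolute value at most $2^{-b}$ times a short number, so it is zero. Write $v:=y(\alpha)-z$. Expanding each $q_i$ about $z$ shows that $-Jv$ is a vector of short quadratic forms in $v$. Therefore
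\[
\|v\|_2\le C'\|v\|_2^2\qquad\text{for some short }C'.
\]
So $v=0$ or $\|v\|_2\ge1/C'$, and~\eqref{eq:close} excludes the latter.

For each $\mu$, the space $W_\mu$ shrinks at most $|T|$ times. Between two such events $K_\mu$ shrinks at most $\binom{|T|+2}2$ times. Since $|T|\le m^2$, this bounds the number of iterations.
\end{proof}

\section{A Randomised Polynomial-time Algorithm for Turnpike}\label{sec:alg}

The algorithm is shown in Figure~\ref{fig:main}. It uses two further parameters, $\varepsilon_2$ and $M_2$, which are chosen below. One pass through Lines~2--5 is a \emph{round}. Within a round, the maps $p\mapsto p^\pm$ and the spaces returned in Line~3 stay fixed, even though $V$ shrinks.

Section~\ref{sec:core} assumed that $V$ contains a solution. To cover the other case, the algorithm outputs `Fail' whenever a step cannot be carried out or the polynomial time bound established below is exceeded. By Line~6, it never outputs a non-solution.

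\begin{figure}[t]
\begin{center}
\begin{tabular}{rp{.88\textwidth}}
\hline
\multicolumn{2}{c}{\bf Turnpike Reconstruction}\\
\hline
&{\bf Input:} A multiset $\Delta$ of $\binom n2$ non-negative integers, written in binary.\\\hline
&{\bf Output:} A solution, or `Fail'.\\\hline
1:&Set $V:=\Q^S$. Repeat Lines~2--5 while $\dim V\ge2$.\\
2:&Compute the least cut $E$ and the polynomial $F$.\\
3:&Run the procedure of Figure~\ref{fig:sig}, obtaining $\alpha$, $\mu$, and $z$.\\
4:&If $y(1/\alpha)=y(\alpha)$, choose $\sigma\in\{+,-\}$ with $c:=a^\sigma(\alpha)<\mu/2$, sieve $V$ by $p\mapsto\theta^cp^\sigma(\alpha)$, and end the round.\\
5:&Otherwise choose $\sigma\in\{+,-\}$ by tossing a coin, and set $c:=a^\sigma(\alpha)$. Draw $M_2$ successive $\varepsilon_2$-samples. Whenever one represents a root $\gamma$ with $\ord_\gamma F=\mu$ and $y(\gamma)=z$, and $\theta^cp^\sigma(\gamma)\ne0$ for some $p$ in the current basis of $V$, sieve $V$ by $p\mapsto\theta^cp^\sigma(\gamma)$.\\
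6:&If some $p\in V$ with $p(1)=n$ has non-negative integer coefficients and satisfies~\eqref{eq:turnpike}, output it. Otherwise output `Fail'.\\
\hline
\end{tabular}
\caption{Algorithm for the Turnpike problem}\label{fig:main}
\end{center}
\end{figure}

\subsection{Analysis of one round}

For a sample in Line~5, the set $\mathcal H$ consists of the $\theta^jF$, the polynomials $N_j-z_jF_\mu$ with denominators cleared, and the $\theta^cp^\sigma$ for $p$ in the current basis of $V$. These too are fixed before the sample is drawn.

Let $\nu(V)$ be the number of non-reciprocal irreducible factors of the greatest common divisor of $V$, counted with multiplicity. It cannot decrease as $V$ shrinks. While $P\in V$, Proposition~\ref{prop:smyth} gives $\nu(V)\le\frac52\log n$.

\begin{proposition}\label{prop:round}
Consider a round that starts with $P\in V$, in which all samples are clean and Line~3 returns.
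\begin{enumerate}
\item If the round ends in Line~4, then $\dim V$ decreases and $P$ remains in $V$.
\item Otherwise $\alpha$ is non-reciprocal, and at least one choice of $\sigma$ is \emph{correct}, meaning that $\ord_\alpha P^\sigma>a^\sigma(\alpha)$. Suppose that the coin gives a correct choice and that at least $m$ samples in Line~5 represent conjugates of $\alpha$. Then $\dim V$ decreases, $P$ remains in $V$, and $\nu(V)$ increases.
\end{enumerate}
\end{proposition}
\begin{proof}
Since $F^*=F$, the number $1/\alpha$ is also a root of $F$ of multiplicity $\mu$. By Propositions~\ref{prop:ind} and~\ref{prop:sig}, roots of multiplicity $\mu$ with equal signatures have equal multiplicities in $P^+$, and hence also in $P^-$.

For Item~1, we obtain $\ord_\alpha P^+=\ord_{1/\alpha}P^+=\ord_\alpha P^-$. Both multiplicities therefore equal $\mu/2$. As $\alpha$ is free, some $\sigma$ has $a^\sigma(\alpha)<\mu/2$. The form used in Line~4 then vanishes at $P$. By the definition of $a^\sigma$ it is non-zero on some basis vector, and~\eqref{eq:drop} applies.

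For Item~2, note that $y(\alpha)=z$ is rational, so every conjugate of $\alpha$ has multiplicity $\mu$ and signature $z$. Since $y(1/\alpha)\ne z$, the root $\alpha$ is non-reciprocal. A correct $\sigma$ exists because $\alpha$ is free. For such a $\sigma$, every root $\gamma$ used in Line~5 satisfies $\ord_\gamma P^\sigma=\ord_\alpha P^\sigma>c$. Hence $P$ survives every sieve.

We claim that $\theta^cp^\sigma(\alpha)=0$ for all $p$ in the final space. If not, then at every stage of Line~5 some basis vector $p$ has $\theta^cp^\sigma(\alpha)\neq0$. The same then holds at every conjugate of $\alpha$. By~\eqref{eq:drop}, each of the $m$ samples representing a conjugate lowers $\dim V$. This is impossible, as $P$ remains in $V\subseteq\Q^S$.

So every $p$ in the final space has $\ord_\alpha p^\sigma>a^\sigma(\alpha)$. By Proposition~\ref{prop:trunc}, $p/g$ vanishes at $\alpha$ if $\sigma$ is $+$, and at $1/\alpha$ if $\sigma$ is $-$. Thus the greatest common divisor gains a non-reciprocal factor. In particular $V$ has shrunk.
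\end{proof}

\subsection{Putting things together}

\theomain*
\begin{proof}
Fix a solution $P$, and consider a round that starts with $P\in V$. We choose the parameters in the following order. Each is polynomial or inverse polynomial in $s$, and each choice excludes an event except with probability $1/(8m)$.

\begin{enumerate}
\item By~\eqref{eq:free} and Proposition~\ref{prop:sample}, an $\varepsilon_1$-sample represents a free root with probability $1/\poly(s)$. Allow the procedure of Figure~\ref{fig:sig} a total of $M_1$ samples, with $M_1$ so large that it meets as many free roots as Proposition~\ref{prop:sig} requires.

\item By Proposition~\ref{prop:smyth}, $F$ has at most $5\log n$ non-reciprocal irreducible factors. Those of degree less than $\varepsilon_2d$ have at most $5\varepsilon_2d\log n$ roots in total. By Item~1 of Proposition~\ref{prop:sample}, we can choose $\varepsilon_2$ so that none of the $M_1$ samples represents such a root.

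\item If Line~5 is reached, then $\alpha$ is non-reciprocal and so has at least $\varepsilon_2d$ conjugates. By Item~2 of Proposition~\ref{prop:sample}, we can choose $M_2$ so that at least $m$ of the samples in Line~5 represent conjugates of $\alpha$.

\item None of these choices depends on $b$. By~\eqref{eq:clean}, we can choose $b$ so that all $M_1+M_2$ samples are clean. We also take $b$ large enough for the estimates in Sections~\ref{sec:pre}--\ref{sec:core}.
\end{enumerate}
With these parameters a round takes polynomial time.

Consider the \emph{guided} version of the algorithm, in which each coin toss is replaced by a correct choice of $\sigma$. By Proposition~\ref{prop:round}, each of its rounds keeps $P$ and lowers $\dim V$, except with probability $1/(2m)$. There are fewer than $m$ rounds. So with probability at least $1/2$ the guided run ends with $V=\Q P$ and outputs $P$. In such a run every execution of Line~5 increases $\nu(V)$, so there are at most $\frac52\log n$ of them.

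The coins are independent of the samples. The actual algorithm therefore follows each such run with probability at least $n^{-5/2}$, and it outputs $P$ with probability at least $\frac12n^{-5/2}$.

This holds for every solution $P$, so there are at most $2n^{5/2}$ solutions. After $\lceil2n^{5/2}\ln(4n^{5/2})\rceil$ independent runs, all of them have appeared with probability at least $1/2$.
\end{proof}

\section{Real Distances and Difference Vectors}\label{sec:app}

\theoapp*
\begin{proof}
For Item~1, determine the sign of $e-e'-e''$ for all $e,e',e''\in S$. Regard the elements of $S$ as unknowns, and these signs as a system of homogeneous linear equations and strict inequalities. The system is feasible, has $O(n^6)$ constraints, and has coefficients of absolute value at most $2$. Linear programming~\cite{schrijver} finds an integer solution of bit-length $\poly(n)$ in time $\poly(n)$.

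Substituting this solution gives an integer instance with the same order and the same relations $e-e'=e''$. Every solution of an instance is a multiset of elements of $S$, and whether such a multiset is a solution depends only on these relations. So the solutions of the two instances correspond.

For Item~2, let $H$ bound the absolute values of the coordinates of the given vectors. The linear map $\lambda(v):=\sum_iv_i(2H+1)^{i-1}$ is injective on $\{-H,\ldots,H\}^k$, and is easily inverted there. Translate a point set with the given differences so that a point minimising $\lambda$ is at the origin. The set then lies in this box, and its image solves the Turnpike instance with one distance $|\lambda(v)|$ for each pair $\pm v$ of given vectors. We list the solutions of that instance, pull each back through $\lambda$, and keep those with the required differences.
\end{proof}

\begin{thebibliography}{99}\small
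\bibitem{BPSW} N.~Balaji, S.~Perifel, M.~Shirmohammadi, and J.~Worrell. Cyclotomic identity testing and applications. In \emph{ISSAC}, 2021.
\bibitem{BHKS} K.~Belabas, M.~van Hoeij, J.~Kl\"uners, and A.~Steel. Factoring polynomials over global fields. \emph{J. Th\'eor. Nombres Bordeaux}, 21, 2009.
\bibitem{blomer} J.~Bl\"omer. A probabilistic zero-test for expressions involving roots of rational numbers. In \emph{ESA}, 1998.
\bibitem{CK} Z.-Z. Chen and M.-Y. Kao. Reducing randomness via irrational numbers. \emph{SIAM J. Comput.}, 29, 2000.
\bibitem{CEP} M.~Cieliebak, S.~Eidenbenz, and P.~Penna. Partial digest is hard to solve for erroneous input data. \emph{Theoret. Comput. Sci.}, 349, 2005.
\bibitem{dakic} T.~Daki\'c. \emph{On the Turnpike Problem}. PhD thesis, Simon Fraser University, 2000.
\bibitem{DGN} A.~Daurat, Y.~G\'erard, and M.~Nivat. The chords' problem. \emph{Theoret. Comput. Sci.}, 282, 2002.
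\bibitem{FGS} M.~Filaseta, A.~Granville, and A.~Schinzel. Irreducibility and greatest common divisor algorithms for sparse polynomials. In \emph{Number Theory and Polynomials}. Cambridge University Press, 2008.
\bibitem{gao} S.~Gao. Factoring multivariate polynomials via partial differential equations. \emph{Math. Comp.}, 72, 2003.
\bibitem{KLL} R.~Kannan, A.~K. Lenstra, and L.~Lov\'asz. Polynomial factorization and nonrandomness of bits of algebraic and some transcendental numbers. \emph{Math. Comp.}, 50, 1988.
\bibitem{LW} P.~Lemke and M.~Werman. On the complexity of inverting the autocorrelation function of a finite integer sequence, and the problem of locating $n$ points on a line, given the $\binom n2$ unlabelled distances between them. IMA Preprint 453, 1988.
\bibitem{LLL} A.~K. Lenstra, H.~W. Lenstra, Jr., and L.~Lov\'asz. Factoring polynomials with rational coefficients. \emph{Math. Ann.}, 261, 1982.
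\bibitem{lenstra} H.~W. Lenstra, Jr. Finding small degree factors of lacunary polynomials. In \emph{Number Theory in Progress}. De Gruyter, 1999.
\bibitem{moroz} G.~Moroz. New data structure for univariate polynomial approximation and applications to root isolation, numerical multipoint evaluation, and other problems. In \emph{FOCS}, 2021.
\bibitem{neff} C.~A. Neff. Specified precision polynomial root isolation is in NC. \emph{J. Comput. System Sci.}, 48, 1994.
\bibitem{patterson} A.~L. Patterson. Ambiguities in the X-ray analysis of crystal structures. \emph{Phys. Rev.}, 65, 1944.
\bibitem{plaisted} D.~A. Plaisted. New NP-hard and NP-complete polynomial and integer divisibility problems. \emph{Theoret. Comput. Sci.}, 31, 1984.
\bibitem{roche} D.~S. Roche. What can (and can't) we do with sparse polynomials? In \emph{ISSAC}, 2018. arXiv:1807.08289.
\bibitem{RS} J.~Rosenblatt and P.~D. Seymour. The structure of homometric sets. \emph{SIAM J. Algebraic Discrete Methods}, 3, 1982.
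\bibitem{schrijver} A.~Schrijver. \emph{Theory of Linear and Integer Programming}. Wiley, 1986.
\bibitem{SSL} S.~S. Skiena, W.~D. Smith, and P.~Lemke. Reconstructing sets from interpoint distances. In \emph{SoCG}, 1990.
\bibitem{smyth} C.~J. Smyth. On the product of the conjugates outside the unit circle of an algebraic integer. \emph{Bull. London Math. Soc.}, 3, 1971.
\bibitem{zhang} Z.~Zhang. An exponential example for a partial digest mapping algorithm. \emph{J. Comput. Biol.}, 1, 1994.
\end{thebibliography}

\appendix

\section{Missing Proof from Section~\ref{sec:sample}}\label{app:sample}

We need a standard estimate from complex analysis.

\begin{proposition}\label{prop:min}
Let $R\ge4$ and $A\ge1$. Let $H$ be an entire function with $|H(u)|\le2^A$ for $|u|\le4R$, and $|H(u_0)|\ge2^{-A}$ for some $|u_0|\le1$. Then $H$ has at most $7A$ zeros in $|u|\le3R$, counted with multiplicity. If $|u|\le2R$ and $H$ has no zero within distance $\eta\le1$ of $u$, then
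\[
|H(u)|\ge2^{-O(A)}\big(\eta/(6R)\big)^{7A}.
\]
\end{proposition}
\begin{proof}
For each zero $\zeta$ with $|\zeta|\le3R$, divide $H$ by the Blaschke factor $4R(u-\zeta)/(16R^2-\bar\zeta u)$. Call the quotient $H_1$. The factors have modulus $1$ on $|u|=4R$, so $|H_1|\le2^A$ on that disc. Each factor has modulus at most $4/5$ at $u_0$. The number of zeros is therefore at most $2A/\log(5/4)<7A$.

The function $A-\log|H_1|$ is non-negative and harmonic on $|u|<3R$, and is at most $2A$ at $u_0$. By Harnack's inequality it is $O(A)$ on $|u|\le2R$. On this last disc each Blaschke factor has modulus at least $|u-\zeta|/(6R)$.
\end{proof}

\propsample*
\begin{proof}
Write $F=\sum_tc_tx^t$. Choose $k\in\{0,\ldots,d-1\}$ uniformly at random and put
\[
G(u):=F\big(e^{(2\pi ik+u)/d}\big)=\sum_tc_te^{2\pi ikt/d}\,e^{tu/d}.
\]
We have $|G(u)|\le2^Le^{4R}$ for $|u|\le4R$. For a lower bound, apply to $G$ the product of the operators $1-\frac dt\frac{\partial}{\partial u}$ over the non-zero exponents $t$ of $F$. The result is the constant $c_0$. By Cauchy's estimates,
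\[
1\le|c_0|\le(1+d)^L\max_{j<L}|G^{(j)}(0)|\le(1+d)^L\,L!\,\max_{|u|\le1}|G(u)|.
\]
Hence Proposition~\ref{prop:min} applies, with $A=O(L^2+R)$, to $G$ and to every sufficiently close approximation of $G$.

Truncate the Taylor series of $G$ and round its coefficients, to obtain $\widetilde G\in\Q(i)[u]$ with $|G-\widetilde G|\le2^{-\beta}$ on $|u|\le4R$. Degree $O(L+R+\beta)$ suffices. Take $\beta$ to be a large enough constant multiple of $A(b+\log R)$. By Proposition~\ref{prop:min}, every zero of $G$ or $\widetilde G$ in $|u|\le2R$ is then within $2^{-3b-1}$ of a zero of the other function.

Approximate all zeros of $\widetilde G$ to within $2^{-3b-1}$, which takes polynomial time~\cite{neff}. List the approximations of modulus at most $R+1$. The list has at most $7A$ entries. Each entry is within $2^{-3b}$ of a zero of $G$, and each zero of $G$ in $|u|\le R$ is within $2^{-3b}$ of an entry. If the list is empty then so is the sample. Otherwise we output $k$ and a uniformly random entry $\widetilde u$.

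For Item~1, a root $\alpha$ can be represented only if $\alpha=e^{(2\pi ik+u)/d}$ with $|u|\le R+2$. This holds for at most $R$ values of $k$.

For Item~2, the sum of $\big|\ln|\alpha|\big|$ over all roots is at most $2\ln\Mah(F)\le2L$. So at most $\varepsilon d/2$ roots have $\big|\ln|\alpha|\big|>4L/(\varepsilon d)$. Every other root has the form $e^{(2\pi ik+u)/d}$ with $|u|\le4L/\varepsilon+\pi\le R$. At least $\varepsilon d/2$ elements of $Y$ are of this form, and each $k$ accounts for at most $7A$ of them. So with probability at least $\varepsilon/(14A)$ some entry of the list represents an element of $Y$. That entry is chosen with probability at least $1/(7A)$.
\end{proof}

\end{document}
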